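\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\Comp}{\mathbb{C}}
\newcommand{\Integer}{\mathbb{Z}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\tensor}{\otimes}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[$Q$-operators and completeness for Belavin's models]%
{$Q$-operators and completeness of the Bethe Ansatz\\
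for Belavin's elliptic vertex models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We construct $Q$-operators for the periodic vertex model defined by
 Belavin's elliptic $R$-matrix, for every rank, every number of sites
 and arbitrary inhomogeneities, assuming only that the crossing
 parameter is not a torsion point. We prove that the joint eigenvalues
 of the transfer matrices correspond bijectively to the solutions of an
 elliptic Wronskian equation, and we determine their multiplicities. As
 the inhomogeneities vary, the spectrum sweeps out a disjoint union of
 punctual Quot schemes. The nested Bethe equations and their sum rules
 follow.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Baxter's solution of the eight vertex model \cite{bax:72} rests on a
commuting family of operators $Q(u)$ which solves a second order
difference equation with the transfer matrix as a coefficient. For a
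model based on $\Comp^n$ the expected form of this {\em $TQ$-relation}
is
\begin{equation}
    \sum_{k=0}^n(-1)^k\,T_k(u)\,
    Q\bigl(u+(\tfrac{n+1}{2}-k)\hbar\bigr)=0,
\label{TQ}
\end{equation}
where $T_k(u)$ is the transfer matrix with auxiliary space
$\Lambda^k\Comp^n$ and $\hbar$ is the crossing parameter. Two questions
decide whether \eqref{TQ} solves the model. Do the operators $Q(u)$
exist? Do the solutions of the resulting equations give the whole
spectrum and nothing else?

For rational $\mathfrak{gl}_n$ chains both answers are known, by the work
of Mukhin, Tarasov and Varchenko \cite{mtv:09}, \cite{mtv:14} and of
Chernyak, Leurent and Volin \cite{clv:22}. The elliptic case is less
developed. For $n=2$ and an even number of sites, Baxter \cite{bax:73}
constructed a $Q$-operator and Takebe \cite{tak:16} extended the
construction to higher spin. Both assume that an intermediate matrix is
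invertible, and the sum rule for the Bethe roots in \cite{tak:16} assumes
diagonalisability as well. Niccoli and Terras \cite{nic-ter:16} described
the spectrum for $n=2$, odd length and generic inhomogeneities. For $n=2$
and even length, Jiang, Liu, Miao and Tan \cite{jlmt:26} formulated
completeness through a Wronskian equation, tested it numerically and
announced a proof.

The elliptic vertex model for $n\geq3$ is that of Belavin \cite{bel:81}.
Its nested Bethe Ansatz \cite{hyz:89} requires, for generic $\hbar$, that
$n$ divide the number of sites $N$. Baxter relations have been obtained
for the related dynamical quantum groups \cite{fel-zha:17},
\cite{zha:18}. To our knowledge neither of the two questions has been
answered for Belavin's model with $n\geq 3$.

In this paper we answer both, for all $n$ and $N$ and every non-torsion
$\hbar$ (Theorem~\ref{thm:main}). The homogeneous chain is included, and
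neither invertibility nor diagonalisability is assumed. The $Q$-operators
also act in all models obtained by fusion, among them those of
\cite{tak:16}.

\medskip
The form of the answer, an identification of the algebra of transfer
matrices with functions on a fibre of a Wronski map, is taken from
\cite{mtv:09}, \cite{mtv:14}. So is the use of symmetric functions of
the inhomogeneities in \S\ref{subsec:Q}. Our proof, however, uses no
Bethe vectors. Put $d=\gcd(n,N)$. The main points are these:
\begin{itemize}
 \item the fusion identities say that the singularities of \eqref{TQ}
       are apparent, and Atiyah's classification of vector bundles then
       provides $n$ entire quasi-periodic solutions;
 \item the multipliers of these solutions live in a complex Lie group
       which contains no compact curve, whereas the total spectrum is
       compact, so the multipliers are rigid;
 \item a dimension count forces the multipliers to coincide, which is the
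       general form of the sum rule, and the remaining solution spaces
       form $d^2$ copies of a punctual Quot scheme;
 \item the degree of this scheme is a count of lattice words, and it
       matches the dimension of the state space exactly.
\end{itemize}

The model and the theorem are stated in \S\ref{sec:model}. The proof
occupies \S\ref{sec:construction} and has five steps. In
\S\ref{sec:eig-val} we deduce the nested Bethe equations and the sum
rules, and \S\ref{sec:conclusion} lists what remains open.
Appendix~\ref{app:R} contains the facts we need about the $R$-matrix, and
Appendix~\ref{app:degree} the computation of the degree.

\subsection*{Notations}

\begin{itemize}
 \item $n\geq2$, $N\geq1$, $d=\gcd(n,N)$, $p=n/d$, $r=N/d$ and
       $\omega=e^{2\pi i/n}$. Thus $\omega^N$ is a primitive $p$-th root
       of unity.
 \item $\operatorname{Im}\tau>0$ and $\Gamma=\Integer+\tau\Integer$.
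 \item $[u]=\theta_{11}(u,\tau)$ is the odd theta function:
       $[u+1]=-[u]$, $[u+\tau]=-e^{-\pi i(2u+\tau)}[u]$.
 \item Unless we say that it varies, $\hbar$ is {\em non-torsion}:
       $\hbar\notin\mathbb{Q}+\tau\mathbb{Q}$.
 \item $u_k=u+(\frac{n+1}{2}-k)\hbar$ for $k=0,\dots,n$.
 \item $\Theta_k$ is the $N$-dimensional space of entire functions with
\[
    t(u+1)=(-1)^Nt(u),\quad
    t(u+\tau)=(-1)^Ne^{-\pi iN(2u+\tau)-2\pi ikN\hbar/n}\,t(u).
\]
 \item $P$ is the permutation of the two factors of a tensor square.
\end{itemize}

\section{Definition of the model and the $Q$-operators}
\label{sec:model}

Let $V=\Comp^n$ have the basis $e_j$ ($j\in\Integer/n\Integer$). Define
$ge_j=\omega^je_j$, $he_j=e_{j-1}$ and $I_\alpha=g^{\alpha_1}h^{\alpha_2}$.
Belavin's $R$-matrix is
\begin{equation}
    R(u)=\frac{[\hbar]}{n}\sum_{\alpha\in(\Integer/n\Integer)^2}
    e^{2\pi i\alpha_2u/n}\,
    \frac{[u+\hbar_\alpha]}{[u][\hbar_\alpha]}\,
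    I_\alpha\tensor I_\alpha^{-1},
    \quad
    \hbar_\alpha=\frac{\hbar+\alpha_1+\alpha_2\tau}{n}.
\label{def:R}
\end{equation}
For $n=2$ it is Baxter's matrix with $\hbar=2\eta$, up to normalisation,
a change of basis and a shift of $u$. The product
\begin{equation}
    L^{(k)}(u)=R_{1q}(u)R_{2q}(u-\hbar)\dotsb R_{kq}(u-(k-1)\hbar)
\label{def:L}
\end{equation}
preserves $\Lambda^kV\tensor V_q$, where $V_q=V$ (Appendix~\ref{app:R}).
We always restrict it to this subspace.

The state space is $\calH=V^{\tensor N}$. Choose inhomogeneities
$\xi_1,\dots,\xi_N\in\Comp$. After a shift of $u$ we may and do assume
$\sum\xi_j=0$, so that $\varphi(u)=\prod_j[u-\xi_j]$ lies in $\Theta_0$.
The transfer matrices are
\begin{equation}
    T_k(u)=\varphi(u)\bar T_k(u),\quad
    \bar T_k(u)=\tr_{\Lambda^kV}
    L^{(k)}_N(u-\xi_N)\dotsb L^{(k)}_1(u-\xi_1),
\label{def:T}
\end{equation}
for $0\leq k\leq n$. We put $\bar T_{n+1}=0$. We call $\xi$ {\em
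separated} if $\xi_i-\xi_j\notin\Gamma\cup(\pm\hbar+\Gamma)$ for all
$i\neq j$. The following properties are of a standard kind. We prove them
in Appendix~\ref{app:R}, since the normalisations matter.

\begin{proposition}
\label{prop:T}
 \textup{(a)} The $T_k(u)$ are entire in $(u,\xi,\hbar)$. They commute
 with each other and with $g^{\tensor N}$ and $h^{\tensor N}$. The matrix
 elements of $T_k$ lie in $\Theta_k$. We have $T_0(u)=\varphi(u)$ and
 $T_n(u)=\varphi(u+\hbar)$. At $\hbar=0$ we have $T_1=n\varphi$.

 \textup{(b)} Up to a conjugation independent of $k$ and $u$, the shift
 $\xi_j\mapsto\xi_j+1$ preserves $\bar T_k$, and the shift
 $\xi_j\mapsto\xi_j+\tau$ multiplies it by $e^{2\pi ik\hbar/n}$.

 \textup{(c)} The matrix $\check R(x)=\frac{[x]}{[x+\hbar]}PR(x)$
 satisfies the braid relation, $\check R(0)=1$ and
 $\check R(x)\check R(-x)=1$. If $s_j$ exchanges $\xi_j$ and $\xi_{j+1}$,
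 then $\check R_{j,j+1}(\xi_j-\xi_{j+1})$ intertwines $T_k(u;\xi)$ with
 $T_k(u;s_j\xi)$.

 \textup{(d)} If $\xi$ is separated and $1\leq k\leq n$, then
 $\bar T_1(u)\bar T_k(u-\hbar)-\bar T_{k+1}(u)$ is regular at every zero
 of $\varphi$.
\end{proposition}

Let $\calB$ be the commutative algebra generated by all $T_k(u)$. Since
$h^{\tensor N}g^{\tensor N}=\omega^Ng^{\tensor N}h^{\tensor N}$, the
dimension of every joint eigenspace of $\calB$ is divisible by $p$.

On entire functions we define
\begin{equation}
    (S_1f)(u)=f(u+1),\qquad
    (S_\tau f)(u)=e^{\pi iN(2u+\tau)/n}f(u+\tau).
\label{def:S}
\end{equation}
Then $S_1S_\tau=\omega^NS_\tau S_1$. Hence $X_1=S_1^p$ and
$X_\tau=S_\tau^p$ commute with both $S_1$ and $S_\tau$.

For an $n$-dimensional space $\calQ$ of entire functions with a basis
$f_1,\dots,f_n$, put
\begin{equation}
    t_k(\calQ;u)=\det\bigl(f_i(u_j)\bigr)_{1\leq i\leq n;\
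    0\leq j\leq n,\ j\neq k}.
\label{def:tk}
\end{equation}
A change of basis multiplies all $t_k$ by one constant. We call
$W(\calQ)=t_0(\calQ)$ the {\em Wronskian}. Every $f\in\calQ$ satisfies
\begin{equation}
    \sum_{k=0}^n(-1)^kt_k(u)f(u_k)=0,
\label{tq}
\end{equation}
and $t_n(u)=t_0(u+\hbar)$. Determinant formulae of this type are familiar
from \cite{klwz:97}.

\begin{definition}
\label{def:Qspace}
 A {\em $Q$-space} is an $n$-dimensional space $\calQ$ of entire
 functions which is preserved by $S_1$ and $S_\tau$, and on which $X_1$
 has a single eigenvalue $a$ and $X_\tau$ a single eigenvalue $b$, with
 $a^d=b^d=(-1)^{nN}$. (Jordan blocks are allowed.) It {\em solves the
 Wronskian equation} if in a suitable basis
\begin{equation}
    W(\calQ)=\varphi.
\label{wronski}
\end{equation}
\end{definition}

Let $Z_e$ be the punctual Quot scheme of $e$-dimensional quotient modules
of $\Comp[[x,y]]^{\oplus r}$, with its reduced structure. It is an
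irreducible projective variety of dimension $re-1$, by a theorem of
Ellingsrud and Lehn \cite{ell-leh:99} and Baranovsky \cite{bar:00}.

\begin{theorem}
\label{thm:main}
 Let $\hbar$ be non-torsion and let $\xi$ be arbitrary.

 \textup{(i)} The formulae $T_k(u)=t_k(\calQ;u)$ give a bijection between
 the joint eigenvalues of $\calB$ on $\calH$ and the $Q$-spaces which
 solve \eqref{wronski}.

 \textup{(ii)} The $Q$-spaces form a variety $\calY$, the disjoint union
 of $d^2$ copies of $Z_d$. The map $W:\calY\to\Proj(\Theta_0)$ is finite
 of degree $d\,n^{N-1}$. If $\mu(\calQ)$ is its local degree at a
 solution $\calQ$, then the corresponding generalised eigenspace has
 dimension $p\,\mu(\calQ)$. For generic $\xi$ all $\mu(\calQ)$ equal $1$
 and $\calB$ is diagonalisable.

 \textup{(iii)} There are entire functions $Q_1(u),\dots,Q_n(u)$ with
 values in $\calB$ such that
\[
    T_k(u)=\det\bigl(Q_i(u_j)\bigr)_{1\leq i\leq n;\
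    0\leq j\leq n,\ j\neq k}\qquad(0\leq k\leq n).
\]
 Each $Q_i$ satisfies \eqref{TQ} and is invertible for generic $u$. The
 operators $S_1$ and $S_\tau$ act on $(Q_1,\dots,Q_n)$ by constant
 matrices with entries in $\calB$.

 \textup{(iv)} Suppose that $\xi_i-\xi_j\notin\hbar+\Gamma$ for all
 $i,j$, and that $\xi_i=\xi_j$ whenever $\xi_i-\xi_j\in\Gamma$, as in the
 homogeneous chain. Let $\calQ$ be a solution at which $\calY$ is smooth.
 Then its generalised eigenspace is a free module of rank $p$ over the
 local ring of the fibre $W^{-1}(\varphi)$ at $\calQ$, and its eigenspace
 has dimension exactly $p$.
\end{theorem}

If $d=1$, then $\calY=\Proj^{N-1}$ is smooth and \eqref{wronski} is a
system of $N$ equations of degree $n$ in $N$ unknowns. In that case (iv)
says that the homogeneous chain has no degeneracy beyond the one forced
by $g^{\tensor N}$ and $h^{\tensor N}$. If $N=n$, then $\calY$ consists
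of $n^2$ copies of the punctual Hilbert scheme of $n$ points in the
plane, and each copy carries $n^{n-2}$ solutions, counted with
multiplicity.

\section{Construction of the $Q$-operators}
\label{sec:construction}

We prove Theorem~\ref{thm:main} in the following order.
\begin{enumerate}
 \item Describe $\calY$ and count the solutions of \eqref{wronski}.
 \item For separated $\xi$, solve \eqref{tq} for every eigenvalue, with
       no control of the multipliers.
 \item Show that the multipliers are rigid. This places one component of
       $\calY$ in the spectrum, up to a twist by a root of unity.
 \item Remove the twist and compare dimensions.
 \item Pass from eigenvalues to operators.
\end{enumerate}

\subsection{The variety of $Q$-spaces}
\label{subsec:Y}

For $(a,b)\in(\Comp^*)^2$ let $\calE_{a,b}$ be the joint eigenspace of
$(X_1,X_\tau)$ in the entire functions, and let $\hat\calE_{a,b}$ be the
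generalised eigenspace. Since
\[
    (X_1f)(u)=f(u+p),\qquad
    (X_\tau f)(u)=e^{\pi ir(2u+p\tau)}f(u+p\tau),
\]
$\calE_{a,b}$ is a space of theta functions of dimension $pr$ for the
lattice $p\Gamma$. For $\theta\in\calE_{a,b}$ the function
\begin{equation}
    \theta(u;s,s')=e^{su}\,
    \theta\Bigl(u+\frac{p(s\tau-s')}{2\pi ir}\Bigr)
\label{frame}
\end{equation}
lies in $\calE_{ae^{ps},be^{ps'}}$. So the spaces $\calE_{a,b}$ form a
holomorphic vector bundle over $(\Comp^*)^2$.

Put $M=\Comp^r\tensor\Comp[\zeta_1,\zeta_2]$, with $x$ and $y$ acting by
$\partial/\partial\zeta_1$ and $\partial/\partial\zeta_2$. By duality
$Z_e$ is the variety of $e$-dimensional submodules $\calT\subset M$. We
write $\calT$ also for the tautological bundle.

\begin{lemma}
\label{lem:module}
 There is an isomorphism $\hat\calE_{a,b}\cong\Comp^p\tensor M$ under
 which the finite-dimensional subspaces preserved by $S_1$ and $S_\tau$
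 are the spaces $\Comp^p\tensor\calT$ with $\calT\in Z_e$, $e\geq0$. On
 such a space $\det S_1=((-1)^{p-1}a)^e$ and
 $\det S_\tau=((-1)^{p-1}b)^e$.
\end{lemma}

\begin{proof}
 On $\hat\calE_{a,b}$ write $X_1=ae^{px}$ and $X_\tau=be^{py}$ with $x$,
 $y$ locally nilpotent. The Taylor coefficients of \eqref{frame} at
 $s=s'=0$ define a homomorphism of $\Comp[[x,y]]$-modules
 $\calE_{a,b}\tensor\Comp[\zeta_1,\zeta_2]\to\hat\calE_{a,b}$. It is
 bijective on the joint kernels of $x$ and $y$, hence injective. Its
 source is an injective module, so its image is a direct summand. A
 complement has zero joint kernel and therefore vanishes.

 The operators $S_1e^{-x}$ and $S_\tau e^{-y}$ have $p$-th powers $a$ and
 $b$, and they commute up to $\omega^N$. They generate the algebra of
 $p\times p$ matrices, which commutes with $x$ and $y$. Hence
 $\hat\calE_{a,b}=\Comp^p\tensor M'$, where $M'$ is an injective, locally
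 nilpotent module with an $r$-dimensional joint kernel. Thus $M'\cong M$.
 On a finite-dimensional invariant subspace $x$ and $y$ are polynomials
 in $X_1$ and $X_\tau$, which gives the description of these subspaces.
 Finally, the eigenvalues of $S_1e^{-x}$ on $\Comp^p$ are all the $p$-th
 roots of $a$, and likewise for $S_\tau$.
\end{proof}

Consequently $\calY$ is the disjoint union of $d^2$ varieties
$\calY_{a,b}\cong Z_d$, each irreducible of dimension $N-1$. They do not
depend on $\hbar$. Since $n-d+nN\equiv N\pmod 2$, the condition on $a$
and $b$ in Definition~\ref{def:Qspace} says that
$\det S_1=\det S_\tau=(-1)^N$ on $\calQ$. As
$\sum_{j\neq k}u_j=nu+k\hbar$, it follows that $t_k(\calQ)\in\Theta_k$.

\begin{lemma}
\label{lem:degree}
 $\int_{Z_d}c_1(\calT^*)^{N-1}=d^{N-2}$.
\end{lemma}

The proof is given in Appendix~\ref{app:degree}.

\begin{lemma}
\label{lem:casorati}
 Let $f_1,\dots,f_m$ be linearly independent elements of
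 $\bigoplus_{|a|=|b|=1}\hat\calE_{a,b}$. Then
 $\det(f_i(u+j\hbar))_{1\leq i,j\leq m}\not\equiv0$.
\end{lemma}

\begin{proof}
 The determinant is non-zero exactly when the $f_i$ are independent over
 the field of $\hbar$-periodic meromorphic functions. So we may enlarge
 their span and assume that $X_1$ and $X_\tau$ preserve it. Put
 $\mathbf f=(f_1,\dots,f_m)$, and let $k$ be maximal with
\[
    w(u)=\mathbf f(u)\wedge\mathbf f(u+\hbar)\wedge\dots\wedge
    \mathbf f(u+(k-1)\hbar)\not\equiv0.
\]
 By maximality $w(u+\hbar)$ is proportional to $w(u)$.

 Under $p\Gamma$ the vector $w$ is multiplied by scalar exponential
 factors and by commuting constant matrices with eigenvalues of modulus
 one. In a basis which makes these matrices lower triangular, the first
 non-zero coordinate $w_1$ of $w$ is a theta function. The poles of
 $w/w_1$ form an $\hbar$-periodic set which is finite modulo $p\Gamma$.
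 This set is empty, because $\hbar$ is non-torsion. The transformation
 law shows that the entire function $w/w_1$ grows at most polynomially.
 It is an $\hbar$-periodic polynomial, hence constant. So $\mathbf f(u)$
 stays in a fixed $k$-dimensional subspace, and $k=m$.
\end{proof}

\begin{proposition}
\label{prop:Y}
 The map $t=[t_0:\dots:t_{n-1}]$ is a closed embedding of $\calY$ into
 $\Proj(\Theta_0\oplus\dots\oplus\Theta_{n-1})$. The map
 $W:\calY_{a,b}\to\Proj(\Theta_0)$ is finite of degree $n^{N-1}/d$.
\end{proposition}

\begin{proof}
 The $t_k$ are linear in the Pl\"ucker coordinates of $\calQ$, and
 $t_0\neq0$ by Lemma~\ref{lem:casorati}. So $t$ and $W$ are morphisms,
 and $W^*\calO(1)=\det\calQ^*=(\det\calT^*)^p$ is ample. Hence $W$ is
 finite, of degree $p^{N-1}d^{N-2}=n^{N-1}/d$.

 Suppose that $f\in\bigoplus_{|a|=|b|=1}\hat\calE_{a,b}$ solves the
 equation \eqref{tq} of $\calQ$. The determinant of size $n+1$ formed by
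 $f$ and a basis of $\calQ$ vanishes, so $f\in\calQ$ by
 Lemma~\ref{lem:casorati}. This shows that $t$ is injective. A Zariski
 tangent vector at $\calQ$ is given by a basis $f_i+\epsilon\dot f_i$
 with $\epsilon^2=0$ and $\dot f_i\in\hat\calE_{a,b}$. If $dt$ kills it,
 then each $\dot f_i$ solves \eqref{tq}. Hence $\dot f_i\in\calQ$, and the
 tangent vector is zero. As $\calY$ is projective, $t$ is a closed
 embedding.
\end{proof}

\subsection{Entire solutions of the $TQ$-relation}
\label{subsec:solutions}

\begin{lemma}
\label{lem:solutions}
 Let $\xi$ be separated and let $(t_k)$ be a joint eigenvalue of $(T_k)$.
 Then \eqref{tq} has an $n$-dimensional space $\calQ$ of entire solutions
 which is preserved by $S_1$ and $S_\tau$. For some $m\in\Integer$ and a
 suitable basis, $W(\calQ)=e^{2\pi imu/\hbar}\varphi(u)$.
\end{lemma}

\begin{proof}
 Put $\bar t_k=t_k/\varphi$. For the column
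 $v(u)=(f(u_1),\dots,f(u_n))^{\mathrm t}$, equation \eqref{tq} reads
 $v(u+\hbar)=C(u)v(u)$. Here $C$ has the first row
 $((-1)^{k-1}\bar t_k)_{k=1}^n$, ones just below the diagonal and zeros
 elsewhere, and $\det C(u)=\varphi(u+\hbar)/\varphi(u)$. The first row of
 $C(u)C(u-\hbar)$ has the entries
\[
    (-1)^{k-1}\bigl(\bar t_1(u)\bar t_k(u-\hbar)-\bar t_{k+1}(u)\bigr),
\]
 and its other rows are rows of $C(u-\hbar)$. By
 Proposition~\ref{prop:T}(d) this product is holomorphic at each zero of
 $\varphi$. It is invertible there, since its determinant is
 $\varphi(u+\hbar)/\varphi(u-\hbar)$.

 Define a locally free subsheaf $\calF\subset\calO_\Comp^n$ as follows.
 Its stalk is $C(u-\hbar)\calO^n$ at the zeros of $\varphi$ and $\calO^n$
 elsewhere. By the previous paragraph
\[
    (S_\hbar v)(u)=C(u)^{-1}v(u+\hbar)
\]
 is an automorphism of $\calF$ covering the translation by $\hbar$. We
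 lift $S_1$ and $S_\tau$ to columns by $v\mapsto v(u+1)$ and
 $v\mapsto D(u)v(u+\tau)$, where
 $D(u)=\diag(e^{\pi iN(2u_k+\tau)/n})_{k=1}^n$. From $t_k\in\Theta_k$ we
 get $C(u+1)=C(u)$ and $C(u)D(u)=D(u+\hbar)C(u+\tau)$. So the lifts
 commute with $S_\hbar$ and preserve $\calF$.

 By means of $X_1$ and $X_\tau$ the sheaf $\calF$ descends to a vector
 bundle on $\Comp/p\Gamma$, which is isomorphic to its translate by
 $\hbar$. This translation permutes the isomorphism classes of the
 indecomposable summands. So a positive multiple of $\hbar$ fixes the
 determinant of every summand. As $\hbar$ is non-torsion, every summand
 has degree zero. By Atiyah's theorem \cite{ati:57}, an indecomposable
 bundle of degree zero is a line bundle of degree zero tensored with the
 bundle defined by a unipotent Jordan block. Hence $\calF$ has a global
 frame in which
\[
    X_1v=v(u+p),\qquad X_\tau v=B\,v(u+p\tau),
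\]
 with a constant matrix $B$. We may take the moduli of its eigenvalues in
 $(|e^{2\pi i\tau}|,1]$. In this frame $S_\hbar v=K(u)v(u+\hbar)$ with
 $K(u)=\sum_jK_je^{2\pi iju/p}$ and $e^{2\pi ij\tau}BK_j=K_jB$. Thus
 $K_j=0$ for $j\neq0$. The derivative $d/du$ in this frame is therefore a
 connection on $\calF$ which commutes with $X_1$, $X_\tau$ and $S_\hbar$.

 Conjugation by $S_1$ and $S_\tau$ defines an action of
 $(\Integer/p\Integer)^2$ on the affine space of all such connections.
 Averaging gives a connection which commutes with $S_1$, $S_\tau$ and
 $S_\hbar$. These operators act on its $n$-dimensional space of
 horizontal sections. On that space write $S_\hbar=e^{\hbar\Xi}$, with
 $\Xi$ a polynomial in $S_\hbar$. The sections $u\mapsto(e^{-u\Xi}v)(u)$,
 for horizontal $v$, are fixed by $S_\hbar$. They form an $n$-dimensional
 space which is preserved by $S_1$ and $S_\tau$ and generates $\calF$.
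 These sections are the columns of the required solutions, and
 $W(\calQ)\not\equiv0$.

 The formula for $\det C$ shows that $W(\calQ)/\varphi$ is
 $\hbar$-periodic. It also has constant multipliers under $\Gamma$. So it
 has no zeros or poles, and it is a constant multiple of some
 $e^{2\pi imu/\hbar}$.
\end{proof}

\subsection{Rigidity of the multipliers}
\label{subsec:rigidity}

We now let the inhomogeneities vary. Every non-zero $\varphi\in\Theta_0$
has the form $c\prod[u-\xi_j]$ with $\sum\xi_j=0$, and we define $T_k$ by
\eqref{def:T} with this $\varphi$. For a finite sum of evaluations
$\lambda(t)=\sum_ic_i\,t_{k_i}(v_i)$ put
\[
    \chi_\lambda(\varphi,\hbar;z)=\det\bigl(z-\lambda(T)\bigr).
\]
By Proposition~\ref{prop:T}(b), (c) and continuity, this depends on
$(c,\xi)$ only through $\varphi$. It is continuous in $\varphi$ and
holomorphic where $\varphi$ has simple zeros. Hence it is holomorphic in
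$(\varphi,\hbar)\in(\Theta_0\setminus\{0\})\times\Comp$.

A tuple $t$ is a joint eigenvalue if and only if
$\chi_\lambda(t_0,\hbar;\lambda(t))=0$ for all $\lambda$. The eigenvalues
are homogeneous in $\varphi$, and $\Proj(\Theta_0)$ is compact. So the
joint eigenvalues for all $\varphi$ form a compact analytic subset
\[
    \Sigma\subset\Proj(\Theta_0\oplus\dots\oplus\Theta_{n-1}),
\]
on which $t_0\neq0$.

\begin{lemma}
\label{lem:rigid}
 There are only countably many $(a,b)\in(\Comp^*)^2$ such that \eqref{tq}
 has a non-zero solution in $\calE_{a,b}$ for some $t\in\Sigma$.
\end{lemma}

\begin{proof}
 The pairs $(t,(a,b))$ for which such a solution exists form a closed
 analytic subset of $\Sigma\times(\Comp^*)^2$, defined by a rank
 condition. Multiplication of solutions by $e^{2\pi iu/\hbar}$ preserves
 this subset. It therefore descends to a closed analytic subset
 $\Sigma'\subset\Sigma\times G$, where
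\[
    G=(\Comp^*)^2/\langle(e^{2\pi ip/\hbar},e^{2\pi ip\tau/\hbar})\rangle
    \cong\Comp^2/\Lambda.
\]
 The group $\Lambda$ is generated by $(1,0)$, $(0,1)$ and
 $(p/\hbar,p\tau/\hbar)$. It is discrete of rank three, since the last
 vector is not real.

 The set $\Sigma'$ is compact. Indeed, a solution in $\calE_{a,b}$ can be
 written as $e^{cu}\theta(u)$ with $\theta\in\calE_{a_0,b_0}$ and
 $|a_0|=|b_0|=1$. With $\kappa=e^{c\hbar}$ the equation becomes
\[
    \sum_k(-1)^k\kappa^{-k}t_k(u)\theta(u_k)=0.
\]
 We may normalise $t$ and $\theta$ so that they range over compact sets
 of non-zero elements. A sequence with $\kappa\to\infty$ would give
 $t_0(u)\theta(u_0)\equiv0$ in the limit, and one with $\kappa\to0$ would
 give $t_0(u+\hbar)\theta(u_n)\equiv0$. Both are impossible. So $c$ is
 bounded modulo $2\pi i\Integer/\hbar$, which proves compactness.

 By Remmert's theorem the image of $\Sigma'$ in $G$ is a compact analytic
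 set. As $G$ is a connected non-compact surface, the image is finite
 unless it contains a curve. So it suffices to show that every
 holomorphic map $F$ from a compact connected Riemann surface to $G$ is
 constant. We use that a holomorphic one-form with real periods vanishes.
 Since $\Lambda$ spans a real hyperplane, some complex linear form
 $\ell\neq0$ is real on $\Lambda$. Then $F^*d\ell=0$, and the periods of
 $F$ lie in $\Lambda\cap\ker\ell$. This group has rank at most one.
 Otherwise the vanishing determinant of two independent elements would be
 a non-trivial rational relation among $1$, $1/\hbar$ and $\tau/\hbar$.
 So there is a linear form $\ell'$, independent of $\ell$, which is real
 on the periods of $F$. Then $F^*d\ell'=0$ as well, and $F$ is constant.
\end{proof}

For $m\in\Integer/n\Integer$ let $t^{(m)}(\calQ)$ be the tuple
$(\omega^{mk}t_k(\calQ))_k$.

\begin{lemma}
\label{lem:component}
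 There are $m$ and a component $\calY_{a,b}$ such that
 $t^{(m)}(\calY_{a,b})\subset\Sigma$.
\end{lemma}

\begin{proof}
 For every separated $\xi$ choose a joint eigenvalue $t$, and a space
 $\calQ$ as in Lemma~\ref{lem:solutions}. Suppose that $(X_1,X_\tau)$ has
 $s$ distinct joint eigenvalues on $\calQ$. They belong to the countable
 set of Lemma~\ref{lem:rigid}. By Lemma~\ref{lem:module}, $\calQ$ then
 lies in one of countably many varieties
\[
    Z_{e_1}\times\dots\times Z_{e_s},\qquad e_1+\dots+e_s=d,
\]
 each of dimension $\sum(re_i-1)=N-s$. The point
 $[\varphi]=[e^{-2\pi imu/\hbar}W(\calQ)]$ depends holomorphically on
 $\calQ$. So the spaces with $s\geq2$ account only for a set of measure
 zero in $\Proj(\Theta_0)$, which has dimension $N-1$.

 Thus $s=1$ for almost all $[\varphi]$. In that case
 $\calQ'=e^{-2\pi imu/(n\hbar)}\calQ$ has Wronskian $\varphi\in\Theta_0$,
 so it is a $Q$-space. The coefficients of \eqref{tq} are determined by
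 $\calQ$ up to a common factor, and hence $t=t^{(m)}(\calQ')$. There are
 finitely many choices of $(m\bmod n,a,b)$. For one of them the closed
 analytic set $\{\calQ'\in\calY_{a,b}\mid t^{(m)}(\calQ')\in\Sigma\}$ has
 an image of positive measure under $W$. This set has dimension $N-1$, so
 it is the whole irreducible variety $\calY_{a,b}$.
\end{proof}

\subsection{Exhaustion of the spectrum}
\label{subsec:count}

\begin{lemma}
\label{lem:inclusion}
 $t(\calY)\subset\Sigma$.
\end{lemma}

\begin{proof}
 Let $\hbar$ vary. Some triple $(m,a,b)$ satisfies
 Lemma~\ref{lem:component} for uncountably many $\hbar$. Fix
 $\calQ\in\calY_{a,b}$ and a basis of it. The Wronskian $W(\calQ)$ is
 non-zero outside a discrete set of $\hbar$. On the complement of this
 set the function
\[
    \hbar\mapsto
    \chi_\lambda\bigl(W(\calQ),\hbar;\lambda(t^{(m)}(\calQ))\bigr)
\]
 is holomorphic and has uncountably many zeros. It vanishes identically.
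 By Lemma~\ref{lem:casorati}, the same triple therefore works for every
 non-torsion $\hbar$.

 Now let $\hbar\to0$. The function $\hbar^{-n(n-1)/2}t_0(\calQ)$ tends to
 $\varphi_0$, the ordinary Wronskian of $\calQ$ up to sign, which is a
 non-zero element of $\Theta_0$. The function
 $\hbar^{-n(n-1)/2}t_1(\calQ)$ tends to $n\varphi_0$, because the
 Vandermonde determinants of $(0,2,\dots,n)$ and $(1,2,\dots,n)$ have
 ratio $n$. On the other hand $T_1=nT_0$ at $\hbar=0$. Hence
 $\omega^m=1$, and $t(\calY_{a,b})\subset\Sigma$.

 To reach the other components, consider
\[
    (H_1f)(u)=f(u+1/N),\qquad (H_\tau f)(u)=e^{2\pi iu/n}f(u+\tau/N).
\]
 The operator $H_1$ commutes with $S_1$, and
 $S_\tau H_1=\omega^{-1}H_1S_\tau$. The operator $H_\tau$ commutes with
 $S_\tau$, and $S_1H_\tau=\omega H_\tau S_1$. So $H_1$ multiplies $b$ by
 $e^{-2\pi i/d}$ and $H_\tau$ multiplies $a$ by $e^{2\pi i/d}$. Together
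 they permute the $d^2$ components transitively. They send
 $\bar t_k=t_k/t_0$ to $\bar t_k(u+1/N)$ and to
 $e^{2\pi ik\hbar/n}\bar t_k(u+\tau/N)$ respectively. By
 Proposition~\ref{prop:T}(b), $\bar T_k$ changes in the same way, up to
 conjugation, when $\xi$ is replaced by
 $\xi+\gamma(1,0,\dots,0)-\frac{\gamma}{N}(1,\dots,1)$ with $\gamma=1$ or
 $\gamma=\tau$. Hence both operations preserve $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\textup{(i), (ii)}]
 For generic $\varphi$, Proposition~\ref{prop:Y} gives
 $d^2\cdot n^{N-1}/d$ solutions of \eqref{wronski} with distinct tuples
 $t(\calQ)$. By Lemma~\ref{lem:inclusion} each tuple is a joint
 eigenvalue, and its eigenspace has dimension at least $p$. Since
\[
    p\cdot d\,n^{N-1}=n^N=\dim\calH,
\]
 these eigenspaces have dimension exactly $p$ and exhaust $\calH$. The
 map $W$ is finite, so we can pass to the limit. For every $\varphi$ and
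 $\lambda$ we obtain
\begin{equation}
    \det\bigl(z-\lambda(T)\bigr)
    =\prod_{W(\calQ)=\varphi}
    \bigl(z-\lambda(t(\calQ))\bigr)^{p\,\mu(\calQ)}.
\label{charpoly}
\end{equation}
 Together with the injectivity of $t$ this proves (i) and (ii).
\end{proof}

In particular $t$ is an isomorphism of $\calY$ onto $\Sigma$.

\subsection{The $Q$-operators and the algebra of transfer matrices}
\label{subsec:Q}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\textup{(iii)}]
 Regard $T=(T_0,\dots,T_{n-1})$ as a vector in $\bigoplus_k\Theta_k$
 whose coordinates are commuting operators. A homogeneous polynomial
 which vanishes on $\Sigma$ annihilates $T$ for generic $\xi$, because
 $\calB$ is then diagonalisable. By continuity it does so for all $\xi$.
 Also $T_0=\varphi$ is a scalar. Since $\Sigma\cong\calY$, we obtain a
 surjective homomorphism $\calO_\varphi\to\calB$, $t_k(u)\mapsto T_k(u)$,
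 where $\calO_\varphi$ is the coordinate ring of the scheme-theoretic
 fibre $W^{-1}(\varphi)$.

 The ring $\calO_\varphi$ is finite-dimensional, so the tautological
 bundle $\calQ$ is free over it. A basis consists of $n$ entire functions
 with values in $\calO_\varphi$, on which $S_1$ and $S_\tau$ act by
 constant matrices. Its Wronskian is $\varphi$ times a unit, and we
 divide the first function by this unit. The minors \eqref{def:tk} are
 then the coordinate functions $t_k(u)$. Let $Q_1,\dots,Q_n$ be the
 images of the basis in $\calB$. The determinant formula follows, and
 \eqref{TQ} follows from \eqref{tq}. The eigenvalues of $Q_i(u)$ are
 members of bases of $Q$-spaces, so none of them vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\textup{(iv)}]
 Denote the given inhomogeneities by $\xi^0$. All matrices
 $\check R(\xi^0_i-\xi^0_j)$ are invertible, so we may reorder the sites
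 and make equal inhomogeneities adjacent. The stabiliser of $\xi^0$ in
 the symmetric group acts on germs of $\calH$-valued functions at
 $\xi^0$ by
\[
    (s_jF)(\xi)=\check R_{j,j+1}(\xi_{j+1}-\xi_j)\,F(s_j\xi).
\]
 This action commutes with the $T_k$ and preserves the value at $\xi^0$.
 Averaging a basis of constant functions gives an invariant frame. In
 this frame the matrix elements of $T_k$ are invariant germs on the
 hyperplane $\sum\xi_j=0$. Such germs are the elements of the analytic
 local ring $\calO$ of $\Proj(\Theta_0)$ at $[\varphi]$.

 The relations used in the proof of (iii) now make $\calH\tensor\calO$ a
 module over the product of the analytic local rings
 $\calO_{\calY,\calQ}$, $\calQ\in W^{-1}(\varphi)$. The summand belonging
 to $\calQ$ is free over $\calO$, so it has depth $N-1$. If $\calY$ is
 smooth at $\calQ$, the Auslander--Buchsbaum formula shows that this
 summand is free over $\calO_{\calY,\calQ}$. Its rank is $p$ by (ii).
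 Reduction modulo the maximal ideal of $\calO$ gives the first assertion.
 The local ring of the fibre is a complete intersection, so its socle is
 one-dimensional. The eigenspace is the socle of a free module of rank
 $p$, and it has dimension $p$.
\end{proof}

Models with higher representations at the sites are obtained by fusion
\cite{che:85}, \cite{tak:95}. Their state spaces are subquotients of
$\calH$, stable under $\calB$, for inhomogeneities arranged in strings of
step $\hbar$. The operators $Q_i(u)$ lie in $\calB$, so they act on every
such subquotient and satisfy the same relations there. For non-torsion
$\hbar$ this gives $Q$-operators for all these models, with any number of
sites, and shows that each of their eigenvalues comes from a $Q$-space.

\section{The eigenvalues of the transfer matrices}
\label{sec:eig-val}

Let $\calQ$ solve \eqref{wronski}. Choose a basis such that $X_1$ and
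$X_\tau$ preserve the span of $f_1,\dots,f_k$ for every $k$, and put
\[
    W_k(u)=\det\bigl(f_i(u+(\tfrac{k+1}{2}-j)\hbar)\bigr)_{1\leq i,j\leq k},
    \qquad W_0=1,\quad W_n=\varphi.
\]
The $W_k$ are non-zero theta functions for the lattice $p\Gamma$. The flag
factorises the operator in \eqref{tq} into operators of first order.
Comparing the coefficients of $f(u_1)$ gives the eigenvalue of $T_1(u)$:
\begin{equation}
    t_1(u)=\varphi(u)\sum_{k=1}^n
    \frac{W_k(w_k+\hbar)}{W_k(w_k)}\,
    \frac{W_{k-1}(w_{k-1}-\hbar)}{W_{k-1}(w_{k-1})},
    \qquad w_k=u+\tfrac{n-k}{2}\hbar.
\label{eigenvalue}
\end{equation}
For $1\leq k<n$ let $\tilde W_k$ be $W_k$ with $f_k$ replaced by
$f_{k+1}$. Jacobi's determinant identity reads
\[
    W_k(u+\tfrac\hbar2)\tilde W_k(u-\tfrac\hbar2)
    -W_k(u-\tfrac\hbar2)\tilde W_k(u+\tfrac\hbar2)
    =W_{k-1}(u)W_{k+1}(u).
\]
Let $v$ be a zero of $W_k$. We set $u=v\pm\hbar/2$ and eliminate
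$\tilde W_k(v)$. The result is the system of {\em nested Bethe equations}
\begin{multline}
    W_{k-1}(v-\tfrac\hbar2)\,W_k(v+\hbar)\,W_{k+1}(v-\tfrac\hbar2)\\
    +W_{k-1}(v+\tfrac\hbar2)\,W_k(v-\hbar)\,W_{k+1}(v+\tfrac\hbar2)=0.
\label{bethe}
\end{multline}
By Theorem~\ref{thm:main}, every eigenvalue has the form
\eqref{eigenvalue}, whether or not $n$ divides $N$. The system
\eqref{bethe} by itself may have further solutions. The physical ones are
exactly those which come from a $Q$-space.

Suppose now that $n$ divides $N$, so that $p=1$ and $r=N/n$. Write
$(-1)^ra=e^{2\pi i\alpha}$ and $(-1)^rb=e^{2\pi i\beta}$. Then
$\alpha,\beta\in\frac1n\Integer$, and
\[
    W_k(u+1)=a^kW_k(u),\qquad
    W_k(u+\tau)=b^ke^{-\pi ikr(2u+\tau)}W_k(u).
\]
So $W_k$ has $kr$ zeros $v^{(k)}_j$ modulo $\Gamma$. For suitable
representatives it is a constant multiple of
$e^{2\pi ik\alpha u}\prod_j[u-v_j^{(k)}]$, and the {\em sum rules} are
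\begin{equation}
    \sum_{j=1}^{kN/n}v^{(k)}_j\equiv k(\beta-\alpha\tau)\pmod\Gamma
    \qquad(1\leq k<n).
\label{sum-rule}
\end{equation}
A single $n$-torsion point $\beta-\alpha\tau$ governs all levels of the
nesting. It labels the $n^2$ components of $\calY$, and each component
carries $n^{N-2}$ eigenvalues, counted with multiplicity. For $n=2$ the
right hand side of \eqref{sum-rule} is a half period, as in
\cite{bax:72} and \cite{tak:16}.

\section{Concluding comments and remarks}
\label{sec:conclusion}

Theorem~\ref{thm:main} reduces the spectral problem of Belavin's periodic
chain to the single equation \eqref{wronski}, with no missing and no
spurious solutions. We end with the limits of the result.

\begin{itemize}
 \item Torsion values of $\hbar$ are excluded. There the group $G$ of
       Lemma~\ref{lem:rigid} contains elliptic curves, and
       Lemma~\ref{lem:casorati} can fail. Formula \eqref{charpoly}
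       extends by continuity to every $\hbar$ for which $W$ vanishes
       nowhere on $\calY$.

 \item For fused models we have shown that every eigenvalue comes from a
       $Q$-space. We have not characterised the $Q$-spaces which belong
       to a prescribed representation at each site. One expects
       conditions of Schubert type, as in the rational case.

 \item We do not claim that the homogeneous chain is diagonalisable. At
       smooth points of $\calY$, part (iv) shows that Jordan blocks occur
       exactly at the multiple solutions of \eqref{wronski}. At singular
       points, which require $d>1$, we have determined the dimension of
       the generalised eigenspace but not that of the eigenspace.

 \item Our $Q$-operators are polynomials in the transfer matrices. They
       are not presented as traces of local operators, and we give no
       formula for the eigenvectors. A local construction would
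       presumably realise the tautological bundle of $Z_d$ in terms of
       representations of the Sklyanin algebra.
\end{itemize}

\appendix

\section{Belavin's $R$-matrix and fusion}
\label{app:R}

We take from the literature (\cite{bel:81}, \cite{tra:85}; see
\cite{loz:14} for the form \eqref{def:R}) the Yang--Baxter equation and
unitarity:
\begin{gather}
    R_{12}(u-v)R_{13}(u)R_{23}(v)=R_{23}(v)R_{13}(u)R_{12}(u-v),
\label{YBE}\\
    R_{12}(u)R_{21}(-u)=\frac{[u+\hbar][u-\hbar]}{[u]^2}.
\label{unitarity}
\end{gather}
By \eqref{def:R}, the matrix $[u]R(u)$ is entire in $(u,\hbar)$ and equals
$[\hbar]P$ at $u=0$. Also $R=1$ at $\hbar=0$, and $R$ commutes with
$g\tensor g$ and $h\tensor h$. Put $F(u,\hbar)=R(u)/[\hbar]$. From
$hg=\omega gh$ and the quasi-periodicity of $[u]$ we get
\begin{equation}
\begin{aligned}
    F(u+1,w)&=g_1^{-1}F(u,w)g_1,\\
    F(u+\tau,w)&=e^{-2\pi iw/n}h_1^{-1}F(u,w)h_1,\\
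    F(u,w+1)&=g_1^{-1}F(u,w)g_2,\\
    F(u,w+\tau)&=e^{-2\pi iu/n}h_1^{-1}F(u,w)h_2.
\end{aligned}
\label{F-period}
\end{equation}
As functions of $w$, the matrices $F(u,w)P$ and $F(w,u)$ have the same
quasi-periodicity and the same residues. For generic $u$ their difference
is a holomorphic section of a sum of non-trivial line bundles of degree
zero, so they are equal. The substitution $\alpha\mapsto-\alpha$ gives
$PF(u,w)P=-F(-u,-w)$. Hence
\begin{equation}
    R(\hbar)P=R(\hbar),\qquad PR(-\hbar)=-R(-\hbar).
\label{degenerate}
\end{equation}

As $\hbar\to0$ we have $R(-\hbar)\to1-P$. So the image of $R(-\hbar)$ is
$\Lambda^2V$ for generic $\hbar$. By \eqref{YBE}, the product
$R_{13}(u)R_{23}(u-\hbar)$ then preserves $\Lambda^2V\tensor V$, and
$R_{12}(u)R_{13}(u-\hbar)$ preserves $V\tensor\Lambda^2V$. This holds for
all $\hbar$ by continuity. In particular \eqref{def:L} preserves
$\Lambda^kV\tensor V_q$.

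\begin{proof}[Proof of Proposition~\ref{prop:T}]
 (a) For $1\leq i<k$, the residue of \eqref{def:L} at $u=i\hbar$ contains
 the factor $R_{iq}(\hbar)P_{i+1,q}=P_{i+1,q}R_{i,i+1}(\hbar)$. It
 vanishes on $\Lambda^kV$ by \eqref{degenerate}. So $[u]L^{(k)}(u)$ is
 entire in $(u,\hbar)$, and so is $T_k$. The quasi-periodicity follows
 from \eqref{F-period}. Commutativity with $g^{\tensor N}$ and
 $h^{\tensor N}$ and the value at $\hbar=0$ follow from the corresponding
 properties of $R$.

 By \eqref{YBE}, a product of $kl$ matrices $R$ intertwines the two
 orders of the monodromy matrices for $\Lambda^kV$ and $\Lambda^lV$. It
 preserves $\Lambda^kV\tensor\Lambda^lV$ by the two invariance properties
 above, and it is generically invertible by \eqref{unitarity}. Taking
 traces gives $[T_k(u),T_l(v)]=0$.

 The operator $L^{(n)}(u)$ acts on $V_q$ and commutes with $g$ and $h$,
 so it is a scalar. Its poles and quasi-periodicity give
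 $L^{(n)}(u)=c(\hbar)[u+\hbar]/[u]$ with $c$ entire. By
 \eqref{F-period}, the shift $\hbar\mapsto\hbar+n$ multiplies
 \eqref{def:L} with $k=n$ by $(-1)^n$. The shift
 $\hbar\mapsto\hbar+n\tau$ multiplies it by
\[
    \prod_{j=0}^{n-1}(-1)^n
    e^{-\pi in^2\tau-2\pi in\hbar-2\pi i(u-2j\hbar-jn\tau)}
    =(-1)^ne^{-\pi in^2\tau-2\pi in(u+\hbar)}.
\]
 These are the multipliers of $[u+\hbar]$. So $c$ is doubly periodic and
 entire, and $c=c(0)=1$. Hence $T_n(u)=\varphi(u+\hbar)$.

 (b) Apply \eqref{F-period}, and move the conjugation to the site $j$ by
 means of the invariance under $g\tensor g$ and $h\tensor h$.

 (c) This is a restatement of \eqref{YBE} and \eqref{unitarity}.

 (d) Identities of this kind are used in \cite{wycs:15} and
 \cite{mai-nic:19}. The product $\bar T_1(u)\bar T_k(u-\hbar)$ is a trace
 over $V\tensor\Lambda^kV$ of a product of $N$ local operators. Each of
 them preserves $\Lambda^{k+1}V$ and induces $L^{(k+1)}$ there. So the
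 difference in (d) is the trace over the quotient by $\Lambda^{k+1}V$. At
 $u=\xi_j$ only the $j$-th local operator has a pole. Its residue is
 proportional to
\[
    P_{1q}\,R_{2q}(-\hbar)\dotsb R_{k+1,q}(-k\hbar).
\]
 Before $P_{1q}$ is applied, the image is antisymmetric in the factors
 $2,\dots,k+1$. By \eqref{degenerate} it is also antisymmetric in the
 pair $(2,q)$. So the residue takes values in
 $\Lambda^{k+1}V\tensor V_q$, and it vanishes on the quotient.
\end{proof}

\section{Proof of Lemma~\ref{lem:degree}}
\label{app:degree}

For $r=1$ the value $d^{d-2}$ agrees with Haiman's formula \cite{hai:98}
for the punctual Hilbert scheme. We treat all $r$ by adding a complete
flag of submodules, a device used in \cite{neg:15}.

A point of $Z_d$ is the same as a $d$-dimensional space $\calT$ with
commuting nilpotent operators $x$, $y$ and a map $j:\calT\to\Comp^r$ such
that $(x,y,j):\calT\to\calT\oplus\calT\oplus\Comp^r$ is injective. The
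embedding into $M$ is $v\mapsto j(e^{\zeta_1x+\zeta_2y}v)$.

Let $\calA_k$ parametrise flags
$0=\calT_0\subset\calT_1\subset\dots\subset\calT_k$, $\dim\calT_i=i$, with
maps $x$, $y$, $j$ such that $(x,y,j)$ is injective and $x$, $y$ send
$\calT_i$ into $\calT_{i-1}$. We do not require $x$ and $y$ to commute.
To extend a point of $\calA_{k-1}$ is to choose a line in
\[
    \mathcal W_k=
    (\calT_{k-1}\oplus\calT_{k-1}\oplus\Comp^r)/(x,y,j)\calT_{k-1}.
\]
So $\calA_k=\Proj(\mathcal W_k)$ is a projective bundle over
$\calA_{k-1}$, with tautological line $\calT_k/\calT_{k-1}$. The rank of
$\mathcal W_k$ is $r+k-1$, and $c(\mathcal W_k)=c(\calT_{k-1})$. Thus
$\calA_d$ is smooth and projective, of dimension $rd+d(d-3)/2$.

The commutator $[x,y]$ is a section of the bundle $\mathcal N$ of
endomorphisms which lower the flag by two steps. This bundle has rank
$(d-1)(d-2)/2$, so the zero locus $\tilde Z$ has expected dimension
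$rd-1=N-1$. Forgetting the flag maps $\tilde Z$ to $Z_d$.

Consider the non-empty open subset of $Z_d$ where $x$ is a single Jordan
block. Over it the flag is unique. The section is transversal there,
because the map $y\mapsto[x,y]$ on strictly triangular matrices has a
kernel of dimension $d-1$ and is therefore onto the fibre of
$\mathcal N$. The variety $Z_d$ is irreducible of dimension $N-1$. Hence
the localised top Chern class of the section \cite[\S14.1]{ful:98} pushes
forward to $[Z_d]$. With $z_k=-c_1(\calT_k/\calT_{k-1})$ this gives
\[
    \int_{Z_d}c_1(\calT^*)^{N-1}
    =\int_{\calA_d}(z_1+\dots+z_d)^{N-1}\prod_{i\leq k-2}(z_k-z_i).
\]

Integration along the fibres of $\calA_k\to\calA_{k-1}$ divides by
$z_k^r\prod_{i<k}(z_k-z_i)$, expands at $z_k=\infty$ and takes the
coefficient of $z_k^{-1}$. So the integral is the coefficient of
$(z_1\dotsb z_d)^{-1}$ in
\[
    \frac{(z_1+\dots+z_d)^{N-1}}
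    {(z_1\dotsb z_d)^r\,(z_2-z_1)(z_3-z_2)\dotsb(z_d-z_{d-1})},
\]
expanded in the region $|z_1|\ll\dots\ll|z_d|$. A monomial
$z_1^{a_1}\dotsb z_d^{a_d}$ of the numerator contributes once if
\begin{equation}
    \sum_{i=1}^k(r-a_i)>0\qquad\text{for all }k=1,\dots,d,
\label{ballot}
\end{equation}
and does not contribute otherwise. The integral is therefore the number
of words of length $N-1$ in the letters $1,\dots,d$ whose letter counts
$a_i$ satisfy \eqref{ballot}.

The integers $r-a_i$ have sum $1$. By the cycle lemma, exactly one of
their $d$ cyclic rotations has all partial sums positive. So exactly one
of the $d$ cyclic relabellings of any word satisfies \eqref{ballot}. The
number of such words is $d^{N-1}/d=d^{N-2}$. \qed

\end{document}
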